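# Modified scattering for large solutions of the relativistic Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove modified scattering for global axisymmetric solutions of the three-dimensional relativistic Vlasov–Maxwell system with compactly supported particle data of arbitrary size. Several species and a fixed repulsive point charge are allowed. Without any symmetry, we show that almost every particle has an asymptotic velocity, identify the asymptotic field, and prove that modified scattering holds if and only if the law of the asymptotic velocity is absolutely continuous. The scattering results also hold for the Vlasov–Poisson system, with charges of both signs or with moving repulsive point charges.

## 1. Introduction

### 1.1. Setting

Write $\langle v\rangle=\sqrt{1+|v|^2}$ and $\hat v=v/\langle v\rangle$, and let $\mathbb B\subset\mathbb R^3$ be the open unit ball. A unit charge moving with constant velocity $w\in\mathbb B$ generates the field $F^w(x-tw)$, where
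$$F^w=(E^w,w\times E^w),\qquad E^w(x)=\frac{(1-|w|^2)\,x}{4\pi\big((1-|w|^2)|x|^2+(w\cdot x)^2\big)^{3/2}} .$$
Consider finitely many species with masses $m_\alpha>0$ and charges $e_\alpha\in\mathbb R$, and a point charge $Z$ at the origin with $Ze_\alpha\ge0$ for all $\alpha$. With $F=(E,B)$, the system is
$$\begin{gathered}\partial_tf_\alpha+\hat v\cdot\nabla_xf_\alpha+\tfrac{e_\alpha}{m_\alpha}(E+ZE^0+\hat v\times B)\cdot\nabla_vf_\alpha=0,\\ \partial_tE=\operatorname{curl}B-j,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho,\quad\operatorname{div}B=0,\end{gathered}\tag{1.1}$$
where $(\rho,j)=\sum_\alpha e_\alpha\int(1,\hat v)f_\alpha\,dv$. For $Z=0$ this is the usual relativistic Vlasov–Maxwell system, with charges of arbitrary signs. For one species and spherical symmetry it is the point charge system studied by Breton [5].

A $C^1$ solution on $[t_0,\infty)$ with $f_\alpha\ge0$ is *admissible* if the supports of the $f_\alpha$ over bounded time intervals are compact (and avoid $x=0$ if $Z\neq0$), and
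$$\int_{|x|>1}|x|^2\,|F(t_0,x)-QF^0(x)|^2dx<\infty,\qquad Q=\int\rho\,dx.\tag{1.2}$$
We choose the origin of time so that $t_0>1$ and the initial supports lie in $|x|<t_0$.

A solution is *axisymmetric* if $f_\alpha(t,Ox,Ov)=f_\alpha(t,x,v)$, $E(t,Ox)=OE(t,x)$ and $B(t,Ox)=OB(t,x)$ for all rotations $O$ about the $x_3$-axis. Swirl and all six field components are allowed.

A *particle* is a point of the disjoint union $\Omega=\bigsqcup_\alpha\{f_\alpha(t_0)>0\}$, which carries the finite measure $\mu=f_\alpha(t_0)\,dx\,dv$. Each particle has a mass $m$, a charge $e$ and a characteristic $(X(t),V(t))$ with $|X(t)|<t$. The *law* of a function on $\Omega$ is the image of $\mu$ under it. Relations between subsets of $\Omega$ hold up to null sets.

### 1.2. Previous results

Small solutions are global (Glassey–Strauss [12]) and exhibit modified scattering (Bigorgne [1], Pankavich–Ben-Artzi [22], Breton [4]). In [1] the field may be large if the distribution function is small. Breton [5] treats small spherically symmetric data with a point charge, following the Vlasov–Poisson results of Pausader–Widmayer [23]. For Vlasov–Poisson, Pausader–Widmayer–Yang [24] removed the symmetry, still for small data.

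For one species and large data, global existence was proved by X. Wang [29] in axial symmetry and by OpenAI [19] without symmetry. These results do not describe the asymptotics, which is stated as an open problem in [18]. To my knowledge, decay or scattering of large solutions was known only in three situations:

- one species in spherical symmetry, where $B=0$ (Horst [13], Pankavich [20]);
- perturbations of solutions already known to decay (Rein [27]);
- solutions constructed from prescribed asymptotic data (Bigorgne [2]).

The situation is similar for Vlasov–Poisson. For general repulsive data, $\|E(t)\|_2\lesssim t^{-1/2}$ (Illner–Rein [14], Perthame [25]) and the velocity support is bounded (Z. Wang [30]). Pankavich [21] proved modified scattering under the hypothesis that $\|E(t)\|_\infty=O(t^{-a})$ for some $a>5/3$.

### 1.3. New results

**Theorem A (dispersion, no symmetry).** *For every admissible solution, $w=\lim_{t\to\infty}X(t)/t$ exists and belongs to $\mathbb B$ for almost every particle, and*
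$$\|X(t)/t-w\|_{L^2(\mu)}+\|\hat V(t)-w\|_{L^2(\mu)}\le Ct^{-1/2},\qquad\int_{|x|<t}(t-|x|)|F|^2dx\le C.$$
*Moreover, weakly in $L^2_{\rm loc}(\mathbb B)$,*
$$t^2F(t,ty)\rightharpoonup F_\infty(y):=\int_\Omega e\,F^w(y-w)\,d\mu .$$

Define the acceleration produced by a field, and its asymptotic value, by
$$\mathsf A_\alpha(u)F=\tfrac{e_\alpha}{m_\alpha}\sqrt{1-|u|^2}\,(\mathrm{Id}-u\otimes u)(E+u\times B),\qquad\Gamma_\alpha(y)=\mathsf A_\alpha(y)(F_\infty+ZF^0)(y).$$
We fix a finite Borel representative of $\Gamma_\alpha$ and usually omit $\alpha$. A set $U\subset\Omega$ *scatters* if the following two statements hold.

1. For almost every particle in $U$, $\hat V(t)\to w$ and there is $x_+\in\mathbb R^3$ with
$$X(t)=tw-(1+\log t)\,\Gamma(w)+x_++o(1).\tag{1.3}$$
2. If $f^U_\alpha$ is the part of $f_\alpha$ carried by the particles of $U$, then
$$f^U_\alpha\big(t,\ x+t\hat v-\Gamma_\alpha(\hat v)\log t,\ v\big)\tag{1.4}$$
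converges strongly in $L^\gamma(\mathbb R^6)$ as $t\to\infty$, for every $1\le\gamma<\infty$.

**Theorem B (main theorem).** *For every axisymmetric admissible solution, $\Omega$ scatters.*

Let $\Sigma$ be a Lebesgue-null Borel set carrying the singular part of the law of $w$. Put
$$\Omega_{\rm ac}=\{w\notin\Sigma\},\qquad\Omega_\theta=\{|X(t)-t\hat V(t)|=O(t^\theta)\},$$
where the constant in $O(t^\theta)$ may depend on the particle.

**Theorem C (criterion, no symmetry).** *For every admissible solution, $\Omega_{\rm ac}$ scatters, and $\Omega_{\rm ac}=\Omega_\theta$ for every $0<\theta<1/3$. The whole plasma scatters if and only if the law of $w$ is absolutely continuous.*

The Vlasov–Poisson versions are Theorem D in Section 8. The proofs use no global existence theorem, and in the following two cases the results apply to all data.

*One species, $Z=0$.* By [19, Theorem 1.1], all data $0\le f(t_0)\in C_c^\infty$, $F(t_0)\in C_b^\infty\cap L^2$ satisfying the constraints launch a unique global smooth solution with compact particle support on bounded time intervals. Hence Theorems A and C hold for all such data satisfying (1.2), and Theorem B holds for all axisymmetric ones.

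*The system of [5].* Take one species, $eZ>0$, and spherically symmetric $C^1_c$ data supported away from $x=0$. Then $dV/dt=aX/|X|^3$ with $0<a_-\le a\le a_+$, so $X\cdot V$ increases. While it is negative, $\langle V\rangle+a_-/|X|$ does not increase. Afterwards $\langle V\rangle+a_+/|X|$ does not increase. So $|V|+1/|X|$ is bounded, and the solution is global by the usual continuation argument [10]. Theorem B therefore removes the smallness assumption of [5] for these data.

The results have limitations. I do not exclude a singular part in the absence of symmetry, and I obtain neither a rate in (1.4) nor $L^\infty$ decay. For several species in (1.1), global existence is a hypothesis. A moving point charge is treated only for Vlasov–Poisson.

### 1.4. Method

A monotonicity formula shows that $p=t\hat V-X$ is $o(t^{1/2})$ on average, whereas scattering requires an exponent below $1/3$. In axial symmetry, conservation of angular momentum removes one dimension from the phase-space count and makes the exponent $1/2$ critical. The asymptotic velocities cannot concentrate on circles, and this supplies the small constant that closes the critical estimate. No uniform pointwise bound on the field or the momenta is needed.

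The monotonicity formula is a relativistic version of the identity in [14, 25], built on the dilation multiplier (cf. [11]). The variables $(X/t,p)$ are those of [9], and the use of asymptotic velocities follows [7]. Section 4 exploits the nonresonance between particles and waves, as in [3, 16]. Section 6 uses maximal functions to compare trajectories, as in Crippa–De Lellis [6] and Jabin–Masmoudi [15].

Implicit constants may depend on the solution and on fixed sets and exponents, but not on $t$.

## 2. Dispersion

Along a characteristic, set
$$q=X/t,\qquad u=\hat V,\qquad p=t(u-q),\qquad \mathfrak p=\langle V\rangle|p|.$$
The energy inequality, together with $Ze_\alpha\geq 0$, gives $\int\langle V\rangle d\mu\le C$.

**Proposition 2.1.** *For all $t\geq t_0$,*
$$t\int\langle V\rangle|u-q|^2d\mu+\int_{|x|<t}(t-|x|)|F|^2dx+\int_{t_0}^\infty\!\!\int|u-q|^2d\mu\,ds\le C.\tag{2.1}$$

*Proof.* Let $\mathfrak e=\frac12|F|^2$, $\Pi=E\times B$ and $\Theta=\mathfrak e\,\mathrm{Id}-E\otimes E-B\otimes B$. Then
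$$\partial_t\mathfrak e+\operatorname{div}\Pi=-j\cdot E,\qquad\partial_t\Pi+\operatorname{div}\Theta=-(\rho E+j\times B),\qquad\operatorname{tr}\Theta=\mathfrak e.$$
With $\omega=x/|x|$ and $\mathfrak a=E-(E\cdot\omega)\omega+\omega\times B$, one has $\mathfrak e-2\omega\cdot\Pi+\omega\cdot\Theta\omega=|\mathfrak a|^2$. Therefore
$$\frac d{dt}\int_{|x|<t}(t\mathfrak e-x\cdot\Pi)=t\int_{|x|=t}|\mathfrak a|^2-\int\big(tj\cdot E-x\cdot(\rho E+j\times B)\big)dx.\tag{2.2}$$

For the particles, define
$$\mathfrak d=1-q\cdot u-\sqrt{1-|q|^2}\sqrt{1-|u|^2}=\tfrac12|u-q|^2+\tfrac12\Big(\sqrt{1-|q|^2}-\sqrt{1-|u|^2}\Big)^2.$$
Since $t\langle V\rangle\mathfrak d=t\langle V\rangle-X\cdot V-\sqrt{t^2-|X|^2}$, differentiation gives
$$\frac d{dt}\big(t\langle V\rangle\mathfrak d\big)=-\frac{\mathfrak d}{\sqrt{1-|q|^2}}+p\cdot\frac{dV}{dt},\qquad\frac d{dt}\frac t{4\pi|X|}=-p\cdot E^0(X).$$
The last integral in (2.2) equals $\int e\,p\cdot(E+u\times B)\,d\mu$. Hence
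$$\mathcal H=\int\Big(mt\langle V\rangle\mathfrak d+\frac{eZt}{4\pi|X|}\Big)d\mu+\int_{|x|<t}(t\mathfrak e-x\cdot\Pi)\,dx$$
satisfies
$$\mathcal H'=-\int\frac{m\,\mathfrak d}{\sqrt{1-|q|^2}}\,d\mu+t\int_{|x|=t}|\mathfrak a|^2 .$$
Since $|\Pi|\le\mathfrak e$, it remains to show that the last term is integrable in time.

In $|x|\ge t$, the field $F-QF^0$ solves the vacuum equations and has the same $\mathfrak a$ as $F$. Form $\mathfrak e,\Pi,\Theta$ from this field, and set
$$Y_0=(t^2+|x|^2)\mathfrak e-2t\,x\cdot\Pi,\qquad Y=(t^2+|x|^2)\Pi-2t\,\Theta x.$$
Then $\partial_tY_0+\operatorname{div}Y=0$. On $|x|=t$ we have $Y_0-\omega\cdot Y=2t^2|\mathfrak a|^2$. Since $\omega\cdot\Theta\omega\le\mathfrak e$, we also have $Y_0+\omega\cdot Y\ge(t-|x|)^2(\mathfrak e+\omega\cdot\Pi)\ge0$ everywhere. Integrate over $\{t_0\le t\le|x|\le2T-t\}$ and let $T\to\infty$. By (1.2),
$$\int_{t_0}^\infty2t^2\int_{|x|=t}|\mathfrak a|^2\,dt\le\int_{|x|>t_0}Y_0(t_0,x)\,dx<\infty.\qquad\blacksquare$$

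Since $dq/dt=(u-q)/t$, the limit $w=\lim q(t)$ exists almost everywhere, and
$$|q(t)-w|^2\le\frac1t\int_t^\infty|u-q|^2ds,\qquad\|q-w\|_{L^2(\mu)}+\|u-w\|_{L^2(\mu)}\lesssim t^{-1/2}.\tag{2.3}$$
Fatou's lemma and the energy bound give $\int(1-|w|^2)^{-1/2}d\mu<\infty$. Thus $|w|<1$ almost everywhere.

By (2.1), $\liminf_{t\to\infty} t\int|u-q|^2d\mu=0$. By (2.3) and Egorov's theorem, there is a sequence $T_i\to\infty$ such that
$$t^{1/2}|q(t)-w|\to0\quad\text{and}\quad T_i^{-1/2}|p(T_i)|\to0\tag{2.4}$$
uniformly outside sets of arbitrarily small measure.

Introduce the rescaled quantities
$$\mathcal F=(\mathcal E,\mathcal B)=t^2(F+ZF^0)(t,ty),\qquad(\varrho,\mathcal J)=t^3(\rho,j)(t,ty).$$
By (2.1), $\mathcal B(t)$ is bounded in $L^2_{\rm loc}(\mathbb B)$, and $\mathcal F(t)$ is bounded in $L^2_{\rm loc}(\mathcal O)$, where $\mathcal O=\mathbb B\setminus\{0\}$. For $A\subset\Omega$, let $n_A(t,y)$ be the density of the law of $q(t)$ on $A$, and let $n=n_\Omega$. Then $|\varrho|+|\mathcal J|\lesssim n$ and $\int n\,dy=\mu(\Omega)$.

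For axisymmetric solutions, let $r=(x_1^2+x_2^2)^{1/2}$, $\xi=(-x_2,x_1,0)$ and $\psi=\int_0^rB_3(t,r',x_3)\,r'dr'$. Maxwell's equations give $\nabla\psi=\xi\times B$ and $\partial_t\psi=-\xi\cdot E$. So the canonical angular momentum
$$\ell=(X\times V)_3+\tfrac em\psi(t,X)=\langle V\rangle(q\times p)_3+\tfrac em\psi(t,X)\tag{2.5}$$
is conserved. In particular, it is bounded on $\Omega$.

**Lemma 2.2 (counting).** *Let $K\subset\mathbb B$ be compact and let $D=3$. If the solution is axisymmetric and $K$ avoids the axis, one may also take $D=2$. At each $y\in K$, the particles with $\mathfrak p\le P$ contribute at most $CP^D$ to $n(t,y)$. Consequently, for $a>0$ and any weight $\chi\ge0$ supported in $K$,*
$$\int\chi\,n_A^{1+a/D}dy\lesssim\int_A\chi(q)\,\mathfrak p^a\,d\mu.\tag{2.6}$$

*Proof.* Let $v_y=y/\sqrt{1-|y|^2}$. From $v-v_y=\langle v\rangle(\hat v-y)+(\langle v\rangle-\langle v_y\rangle)y$ we get $(1-|y|)|v-v_y|\le\langle v\rangle|\hat v-y|$. Thus $\mathfrak p\le P$ confines $v$ to a ball of radius $CP/t$. In the axisymmetric case, (2.5) also confines $v$ to a slab of width $C/t$. The first claim follows because $n=t^3\sum\int f_\alpha(t,ty,v)dv$ and $f_\alpha$ is bounded. For (2.6), split at $\mathfrak p=P$ and optimize $P$ at each $y$. ∎

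We record two consequences that need no symmetry:
$$\|n(t)\|_{L^{4/3}(K)}\lesssim t^{3/8},\qquad\|\mathcal J-y\varrho\|_{L^{5/4}(K)}\lesssim1.\tag{2.7}$$
The first follows from (2.6), since $\int\mathfrak p\,d\mu\lesssim t^{1/2}$ by (2.1) and Cauchy–Schwarz. For the second, let $\mathcal K$ be the density of the image of $\mathfrak p|u-q|\mu$ under $q$. It is bounded in $L^1$ by (2.1). On $K$ we have $|\mathcal J-y\varrho|\lesssim P^4/t+\mathcal K/P$, and we take $P=\mathcal K^{1/5}$.

**Lemma 2.3.** *The law of $w$ has no atoms. In the axisymmetric case it gives no mass to the axis or to any circle about the axis.*

*Proof.* Suppose that $w$ lies in one of these sets on a set $A$ with $\mu(A)>0$. Shrinking $A$, we may assume that $|w|\le a<1$ on $A$ and that, at the times $T_i$,
$$|q-w|\le\epsilon_iT_i^{-1/2},\qquad\mathfrak p\le\epsilon_iT_i^{1/2},\qquad\epsilon_i\to0 .$$
Lemma 2.2 gives $\mu(A)\lesssim\epsilon_i^6$ for a point and $\mu(A)\lesssim\epsilon_i^4$ for a circle. Both are contradictions.

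For the axis, the term $\langle V\rangle(q\times p)_3$ in (2.5) is $O(\epsilon_i^2)$. Let $\mathfrak b_i(y_3)$ be the $L^2$ norm of $\mathcal B(T_i)$ on the horizontal section of $\{|y|\le(1+a)/2\}$ at height $y_3$. Then $\int\mathfrak b_i^2\,dy_3\lesssim1$, and Cauchy–Schwarz gives $|\psi(T_i,X)|\lesssim T_i^{-1/2}\mathfrak b_i(q_3)$ on $A$.

For $\tau>0$, the particles of $A$ with $|\psi|>\tau$ therefore have $q(T_i)$ in a set of volume $O(\tau^{-2}T_i^{-2})$. Since $n_A(T_i)\lesssim T_i^{3/2}$, their measure tends to zero. Hence $\ell=0$ almost everywhere on $A$. But $\{\ell=0\}$ is a null set of initial conditions, because off the axis $\ell$ is a nonconstant affine function of $v$. ∎

In particular, $w\in\mathcal O$ almost everywhere.

## 3. The asymptotic field

The function $F_\infty$ is locally integrable, because $\int_{|x|<a}|E^w|\,dx=a$ for every $w$. The next proposition completes the proof of Theorem A.

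**Proposition 3.1.** *If $\varphi$ is smooth and supported in $|y|\le a<1$, then*
$$|\langle T^2F(T,T\cdot)-F_\infty,\varphi\rangle|\le C_aT^{-1/2}\|\varphi\|_{C^2}.$$

*Proof.* Take $\varphi$ with values in $\mathbb R^3$. For $s\le1$ put
$$\phi(s,x)=\frac{1-s}{4\pi}\int_{S^2}\varphi\big(x+(1-s)\omega\big)\,d\omega .$$
This solves the wave equation with $\phi(1)=0$ and $\partial_s\phi(1)=-\varphi$, and it is supported in $\big||x|-(1-s)\big|\le a$. Let $s_a=(1-a)/3$. Then $\phi(s)$ vanishes near $\{|x|\le|s|\}$ for $s\le s_a$, and near $\{|x|\le s_a\}$ for $0\le s\le s_a$.

For any solution of Maxwell's equations, $\mathcal P(s)=-\langle E,\partial_s\phi\rangle+\langle B,\operatorname{curl}\phi\rangle$ satisfies
$$\mathcal P(1)=\langle E(1),\varphi\rangle,\qquad\mathcal P'=\langle\rho,\operatorname{div}\phi\rangle+\langle j,\partial_s\phi\rangle .$$

Apply this first to $F^w(x-sw)$. Then $\mathcal P$ is constant for $s\le s_a$. As $s\to-\infty$, the support of $\phi(s)$ has volume $O(s^2)$, the field there is $O(s^{-2})$, and $\partial\phi=O(|s|^{-1})$. So $\mathcal P=0$ for $s\le s_a$, and
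$$\langle E^w(\cdot-w),\varphi\rangle=\int_{s_a}^1(\operatorname{div}\phi+w\cdot\partial_s\phi)(s,sw)\,ds.\tag{3.1}$$

Now apply it to $T^2F(Ts,Tx)$, starting at $s_0=t_0/T$. We may assume $s_0\le s_a$. By the case $w=0$ above, $QF^0$ contributes nothing to $\mathcal P(s_0)$. Thus, by (1.2),
$$|\mathcal P(s_0)|\lesssim\|\varphi\|_{C^1}T^{1/2}\|F(t_0)-QF^0\|_{L^2(|x|>s_aT)}\lesssim T^{-1/2}\|\varphi\|_{C^1}.$$
Moreover,
$$\mathcal P(1)-\mathcal P(s_0)=\int_\Omega e\int_{s_a}^1\big(\operatorname{div}\phi+u(Ts)\cdot\partial_s\phi\big)\big(s,sq(Ts)\big)\,ds\,d\mu .$$
Comparing with (3.1) and using (2.3) proves the claim for $E$. For $B$, argue in the same way with $-\langle B,\partial_s\phi\rangle-\langle E,\operatorname{curl}\phi\rangle$, whose derivative is $\langle j,\operatorname{curl}\phi\rangle$. ∎

## 4. Decomposition of the force

The field $\mathcal F$ is controlled only in $L^2$. We write the force as a derivative along straight lines plus a more regular remainder.

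Fix a compact set $K\subset\mathcal O$. Choose $c_0>0$ and $\eta\in C_c^\infty(\mathcal O;[0,1])$ with $\eta=1$ on the closed $2c_0$-neighbourhood of $K$, and let $K'=\operatorname{supp}\eta$. Write
$$\mathcal D=t\partial_t+(u-y)\cdot\nabla_y,\qquad Ih=|y|^{-2}*h .$$

**Proposition 4.1.** *For each species there are functions $G(t,y,u)$ and $R(t,y,u)$ such that*
$$\eta(u)\eta(y)\,\mathsf A(u)\mathcal F(t,y)=\mathcal DG+R.\tag{4.1}$$
*They vanish for $u\notin K'$, and they and all their $u$-derivatives are $C^1$. There are functions $g,b,k$ of $(t,y)$ with $1\le g\le b$, $b^2\le k$ and*
$$\|g(t)\|_{L^6(\mathbb B)}+\|b(t)\|_{L^2(\mathbb B)}\lesssim1,\qquad\|k(t)\|_{L^1(\mathbb B)}\le C_\epsilon t^\epsilon\quad\text{for all }\epsilon>0,\tag{4.2}$$
*such that, for $|\nu|\le2$, $y,y'\in\mathbb B$ and all $t,u$,*
$$\begin{gathered}|\partial_u^\nu G|\lesssim g,\qquad|R|\lesssim g+In,\\ 1_{K'}|\mathcal F|+|\partial_u^\nu R|+|\nabla_y\partial_u^\nu G|+|t\partial_t\partial_u^\nu G|\lesssim b,\end{gathered}\tag{4.3}$$
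$$\begin{aligned}|\partial_u^\nu G(y)-\partial_u^\nu G(y')|&\lesssim\big(b(y)+b(y')\big)|y-y'|,\\ |R(y)-R(y')|&\lesssim\big(k(y)+k(y')\big)|y-y'|.\end{aligned}\tag{4.4}$$
*Finally, for some $G_\infty\in L^1(K)$,*
$$\|G(t,y,y)-G_\infty(y)\|_{L^1(K)}+\|R(t,y,y)-\Gamma(y)\|_{L^1(K)}\lesssim t^{-1/10}.\tag{4.5}$$

*Proof.* **Construction.** Let $\mathsf L(E,B)=(\operatorname{curl}B,-\operatorname{curl}E)$, so that $\mathsf L^2=\Delta-\nabla\operatorname{div}$ on each of the two fields. The localized field $\tilde F=\eta(x/t)(F+ZF^0)$ satisfies
$$\partial_t\tilde F=\mathsf L\tilde F+S_1,\qquad\operatorname{div}\tilde F=S_2.$$
Here $t^3S_i(t,ty)$ is a linear combination of $\eta\varrho$, $\eta\mathcal J$, and components of $\mathcal F$ multiplied by fixed smooth functions supported in $K'$.

For constant $u\in\mathbb B$, the operator $\Delta_u=\Delta-(u\cdot\nabla)^2$ is elliptic, with fundamental solution $-\frac1{4\pi}\big((1-|u|^2)|x|^2+(u\cdot x)^2\big)^{-1/2}$. Applying $\Delta_u^{-1}(\mathsf L-u\cdot\nabla)$ to $(\partial_t+u\cdot\nabla)\tilde F=(\mathsf L+u\cdot\nabla)\tilde F+S_1$ gives
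$$\tilde F=(\partial_t+u\cdot\nabla)\,\Delta_u^{-1}(\mathsf L-u\cdot\nabla)\tilde F+\Delta_u^{-1}\big(\nabla S_2-(\mathsf L-u\cdot\nabla)S_1\big).$$
Write $\Delta_u^{-1}(\mathsf L-u\cdot\nabla)\tilde F=t^{-1}G_0(t,x/t,u)$. The first term on the right is then $t^{-2}(\mathcal DG_0-G_0)$. Multiply by $t^2\eta(u)\mathsf A(u)$, set $G=\eta(u)\mathsf A(u)G_0$, and include $-G$ in $R$. This gives (4.1), with
$$G=\mathsf k_1(\cdot,u)*(\eta\mathcal F),\qquad R=\mathsf k_2(\cdot,u)*\mathcal S .$$
The components of $\mathcal S$ have the same form as $t^3S_i$. The kernels are smooth for $y\ne0$, homogeneous of degree $-2$ in $y$, and supported in $u\in K'$. The stated regularity follows because the sources are $C^1$ and compactly supported in $y$.

**Bounds.** Let $\mathsf M$ be the Hardy–Littlewood maximal operator. Summing over species where necessary, put
$$g=1+I(1_{K'}|\mathcal F|),$$
$$b=g+1_{K'}|\mathcal F|+\sum_{|\nu|\le2}\Big(\sup_u|\partial^\nu_uR|+\mathsf M\sup_u|\nabla_y\partial_u^\nu G|\Big),\qquad k=b^2+\mathsf M\sup_u|\nabla_yR| .$$
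Then (4.3) is immediate, using (4.1) for the time derivative. Estimate (4.4) is the standard inequality $|h(y)-h(y')|\lesssim|y-y'|\big(\mathsf M|\nabla h|(y)+\mathsf M|\nabla h|(y')\big)$, which holds at all points for $h\in C^1$.

To prove (4.2), note that $\sup_u|h|\le\int|\partial_{u_1}\partial_{u_2}\partial_{u_3}h|\,du$ for $h$ compactly supported in $u$. By Minkowski's inequality it suffices to estimate each $u$-derivative at fixed $u$. The Hardy–Littlewood–Sobolev (HLS) and Calderón–Zygmund inequalities bound $g$ in $L^6(\mathbb B)$ and $\nabla_y\partial_u^\nu G$ in $L^2$.

Since $\varrho=\operatorname{div}\mathcal E$ on $\mathcal O$, (2.7) shows that $\mathcal S$ is a sum of first derivatives of functions bounded in $L^2$ and of functions bounded in $L^{6/5}$. Hence $\partial_u^\nu R$ is bounded in $L^2$. For $1<\gamma\le4/3$ we also have
$$\|\nabla_y\partial_u^\nu R\|_\gamma\lesssim1+\|n\|_{L^\gamma(K')}.$$
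By interpolation between the mass bound and (2.7), this is $O(t^\epsilon)$ when $\gamma$ is close to $1$. The maximal theorem now gives (4.2).

**Convergence.** The sources $\eta\mathcal F$ and $\mathcal S$ are bounded in $L^1$. By (2.3) and Proposition 3.1, they converge at rate $t^{-1/2}$ in the dual of $C^2$. Split each kernel smoothly at $|y|\sim h$. Uniformly in $u$, the inner part is dominated by a function of $L^1$ norm $O(h)$, and the outer part has $C^2$ norm $O(h^{-4})$.

So $G(t,y,y)$ and $R(t,y,y)$ are Cauchy in $L^1(K)$ with error $O(h+h^{-4}t^{-1/2})$. Take $h=t^{-1/10}$. To identify the limit of $R$, put $u=y\in K$ in (4.1), integrate against $dt/t$ over $[T,2T]$, and use Theorem A. ∎

From now on **a dot denotes $t\,d/dt$**, and functions of $(t,y,u)$ are evaluated at $(t,q(t),u(t))$ unless stated otherwise. The characteristic equations are
$$\dot q=p/t,\qquad\dot p=t\dot u=\mathsf A(u)\mathcal F .$$
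Define $\tilde p=p-G$. When $q\in K$, (4.1) gives
$$\dot{\tilde p}=(1-\eta(u))\,\mathsf A(u)\mathcal F+R-(\nabla_uG)\,\dot u.\tag{4.6}$$

**Lemma 4.2.** *If $q\in K$ and $|\tilde p|\le c_0t$, then*
$$u\in K',\qquad\mathfrak p\lesssim\min(t,|\tilde p|+g),\qquad|\dot{\tilde p}|\lesssim|R|+gb/t .$$

*Proof.* If $\eta(u)\ne1$, then $|p|>2c_0t$, so $|G|\ge c_0t$. This forces $u\in K'$ and $g\gtrsim t$. So in all cases $u\in K'$ and $1-\eta(u)\lesssim g/t$. Now use (4.3) and (4.6). ∎

**Lemma 4.3.** *Let $0<\theta<1$. Almost every particle with $w\in\operatorname{int}K$ and $\tilde p=O(t^\theta)$ belongs to $\Omega_{4\theta}$.*

*Proof.* These particles are covered by countably many sets $A$ on which $q\in K$ and $|\tilde p|\le Lt^\theta\le c_0t$ for all $t\ge T$. Lemmas 2.2 and 4.2 give $n_A\lesssim t^{3\theta}+g^3$. Hence, by (4.2),
$$\int_A|\dot p|\,d\mu\lesssim\int_Kb\,(t^{3\theta}+g^3)\,dy\lesssim t^{3\theta}.$$
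Thus $\int_T^\infty t^{-4\theta}|\dot p|\,dt/t<\infty$ almost everywhere on $A$, which implies $p=O(t^{4\theta})$. ∎

## 5. The critical estimate in axial symmetry

**Proposition 5.1.** *If the solution is axisymmetric, then $\Omega_\theta=\Omega$ for every $\theta>0$.*

*Proof.* Apply Section 4 with $K=\{|y|\le a,\ r(y)\ge1-a\}$, where $a<1$. By Lemmas 2.3 and 4.3, it suffices to show that, for each $\epsilon>0$, almost every particle with $w\in\operatorname{int}K$ has $\tilde p=O(t^{2\epsilon})$. Define
$$\zeta(y)=\min\big(1,\operatorname{dist}(y,\mathbb R^3\setminus K)\big),\qquad\Lambda=\min(|\tilde p|,c_0t),$$
$$\mathcal M(t)=\int\zeta(q)^2\Lambda\,d\mu,\qquad\mathcal N(t)=\int\zeta^2n^{3/2}dy .$$
By Young's inequality and (4.2), for any $\epsilon>0$,
$$\int\zeta^2gn\,dy\le\epsilon\mathcal N+C_\epsilon.\tag{5.1}$$

**Step 1: $\mathcal N\lesssim1+\mathcal M$.** By (2.6) with $D=2$, we have $\mathcal N\lesssim\int\zeta(q)^2\mathfrak p\,d\mu$. Particles with $|u-q|\ge c_0$ satisfy $\mathfrak p\lesssim t\langle V\rangle|u-q|^2$, so they contribute $O(1)$ by (2.1). The other particles with $q\in K$ have $u\in K'$ and $\mathfrak p\lesssim|p|\lesssim\Lambda+g$. The claim follows from (5.1).

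**Step 2: a differential inequality.** The derivative of $\zeta(q)^2$ contributes at most $C|u-q||\tilde p|$ to the derivative of $\zeta(q)^2\Lambda$. Where $|\tilde p|>c_0t$, we have $\dot\Lambda=c_0t\lesssim|\tilde p|^2/t$. Both expressions are $O(t|u-q|^2+|G|^2/t)$. Where $|\tilde p|\le c_0t$, we use Lemma 4.2. Hence, for almost every $t$,
$$\big(\zeta(q)^2\Lambda\big)^{\textstyle\cdot}\le\Upsilon:=C\Big(t|u-q|^2+1_K(q)1_{K'}(u)\frac{gb}t+\zeta^2(g+In)\Big).$$

Let $n'$ be the part of $n$ due to particles with $u\in K'$. Lemma 2.2 with $D=2$ gives $n'\lesssim t^2$ on $K$, and
$$\int_K(n')^2dy\lesssim\int|p|^2d\mu\lesssim t.$$
Hence $\|n'\|_{L^3(K)}\lesssim t$, and $t^{-1}\int_Kgb\,n'\lesssim1$ by Hölder's inequality. Together with (2.1), this yields
$$\int\Upsilon\,d\mu\lesssim1+\int\zeta^2gn\,dy+\int\zeta^2n\,In\,dy.\tag{5.2}$$

**Step 3: the interaction term.** Let $\bar y=(r(y),y_3)$ and $0<h<1/2$. Let $\mathfrak m(h,t)$ be the supremum of $\mu\{\bar q(t)\in\square\}$ over squares $\square$ of side $3h$. We have $q\to w$ almost everywhere, and by Lemma 2.3 the law of $\bar w$ has no atoms. Therefore
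$$\lim_{h\to0}\ \limsup_{t\to\infty}\ \mathfrak m(h,t)=0.\tag{5.3}$$

Write
$$\int\zeta^2n\,In\,dy=\iint\frac{\zeta(y)^2n(y)n(y')}{|y-y'|^2}\,dy\,dy'.$$
The region $|y-y'|\ge h\zeta(y)$ contributes $O(h^{-2})$. In its complement, both points lie in $K$, $|y-y'|<h$, and $\zeta(y)\le2\zeta(y')$. If $\vartheta$ is the difference of their azimuthal angles, then
$$|y-y'|^2=|\bar y-\bar y'|^2+4rr'\sin^2(\vartheta/2),\qquad\text{so}\qquad\int\frac{d\vartheta}{|y-y'|^2}\lesssim\frac1{|\bar y-\bar y'|}.$$

Tile the $\bar y$-plane by squares $\square$ of side $h$, and let $3\square$ be the concentric square of side $3h$. By the planar HLS inequality and Hölder's inequality, the near region contributes at most a constant times
$$\sum_\square\|\zeta n\|_{L^{4/3}(3\square)}^2\le\sum_\square\Big(\int_{3\square}1_Kn\,d\bar y\Big)^{1/2}\int_{3\square}\zeta^2n^{3/2}d\bar y\lesssim\mathfrak m(h,t)^{1/2}\mathcal N.$$
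The implicit constants are independent of $h$.

**Step 4: conclusion.** Given $\epsilon>0$, choose $h$ small and then $T$ large, using (5.3). The previous steps and (5.1) give
$$\dot{\mathcal M}\le\int\Upsilon\,d\mu\le\epsilon\mathcal M+C_\epsilon\qquad(t\ge T).$$
Therefore $\mathcal M$ and $\int\Upsilon\,d\mu$ are $O(t^\epsilon)$. It follows that $\int_T^\infty t^{-2\epsilon}\Upsilon\,dt/t<\infty$ almost everywhere, and hence $\zeta(q)^2\Lambda=O(t^{2\epsilon})$ almost everywhere. If $w\in\operatorname{int}K$, then $\zeta(q)\to\zeta(w)>0$. For $2\epsilon<1$ this gives $\tilde p=O(t^{2\epsilon})$. ∎

## 6. Slow growth implies scattering

No symmetry is used in this section. With Proposition 5.1, the following result proves Theorem B.

**Proposition 6.1.** *If $0<\theta<1/3$, then $\Omega_\theta\subset\Omega_{\rm ac}$. Moreover, $\Omega_{1/10}$ scatters.*

We treat one species at a time. Choose $3\theta<\beta<\lambda<1$. After discarding a subset of $\Omega_\theta$ of arbitrarily small measure, we obtain a set $A$, a compact $K\subset\mathcal O$ and constants $L,T_0$ such that on $A$, for all $t\ge T_0$,
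$$q,u\in K,\qquad|p|\le Lt^\theta,\qquad\int_{T_0}^tk(s,q(s))\frac{ds}s\le Lt^\beta.\tag{6.1}$$
To see this, arrange the first two conditions first. They give $n_A\lesssim t^{3\theta}$, so $\int_Ak\,d\mu\lesssim t^{3\theta+\epsilon}$. Hence $\int_{T_0}^\infty t^{-\beta}k\,dt/t<\infty$ almost everywhere on $A$. The third condition follows after increasing $L$ and shrinking $A$.

The same bound shows that
$$A_T=A\cap\{k(T,q(T))\le T^\beta\}$$
satisfies $\mu(A\setminus A_T)\to0$ as $T\to\infty$.

### 6.1. Comparison of two trajectories

For two particles, write $\delta q=q_1-q_2$, and similarly for other quantities.

**Lemma 6.2.** *There are numbers $\epsilon_T\to0$ such that, for large $T$, any two particles of $A_T$ satisfy*
$$|\delta q(t)-\delta q(T)|\le\epsilon_T\big(|\delta q(T)|+T^{-\lambda}|\delta p(T)|\big),\qquad t\ge T.\tag{6.2}$$
*If also $\beta+\lambda<1$ and $w_1=w_2$, then*
$$|\delta X(t)|\le(1+\epsilon_T)|\delta p(T)|,\qquad t\ge T.\tag{6.3}$$

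*Proof.* For fixed $u'$ and $|\nu|\le2$, the dotted derivative of $\partial_u^\nu G(t,q(t),u')$ is $O(b)$ by (4.3). So (6.1) gives
$$\sup_{u'}|\partial_u^\nu G(t,q(t),u')|\lesssim t^\beta\quad\text{on }A.$$
Let $H=\nabla_uG$, and set
$$\bar b=b(t,q_1)+b(t,q_2),\qquad\kappa=k(t,q_1)+k(t,q_2)+t^\beta .$$
Then $\bar b\le\bar b^2\le2\kappa$ and $\kappa(T)\le3T^\beta$. Also $\int_t^\infty\kappa s^{-a}\,ds/s\lesssim t^{\beta-a}$ for $a>\beta$. Proposition 4.1 yields
$$|\delta G|+|\delta H|\lesssim\bar b|\delta q|+t^\beta|\delta u|,\qquad|\delta R|\lesssim\kappa|\delta q|+\bar b|\delta u|,\qquad t|\dot u_i|+|\dot H_i|\lesssim\bar b .$$

On $A$, equation (4.6) reads $\dot{\tilde p}=R-H\dot u$. To eliminate $\delta\dot u$, define
$$W=\delta p-\delta G+H_2\,\delta u,\qquad\text{so that}\qquad\dot W=\delta R-\delta H\,\dot u_1+\dot H_2\,\delta u .$$
Thus
$$|W-\delta p|\lesssim\bar b|\delta q|+t^\beta|\delta u|,\qquad|\dot W|\lesssim\kappa|\delta q|+\bar b|\delta u|.$$
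Since $\delta u=\delta q+\delta p/t$ and $\beta<1$, for large $t$ we get $|\delta u|\lesssim(1+\bar b/t)|\delta q|+|W|/t$. Consequently
$$\begin{gathered}|W-\delta p|\lesssim\kappa|\delta q|+t^{\beta-1}|W|,\\ |\dot W|\lesssim\kappa\big(|\delta q|+|W|/t\big),\qquad|\delta\dot q|\lesssim\big(\kappa|\delta q|+|W|\big)/t.\end{gathered}\tag{6.4}$$

Let $N=|\delta q|+t^{-\lambda}|W|$. Both $\dot N$ and $|\delta\dot q|$ are at most $C(\kappa t^{-\lambda}+t^{\lambda-1})N$. The integral of this coefficient against $dt/t$ over $[T,\infty)$ is $O(T^{\beta-\lambda}+T^{\lambda-1})$. Moreover $N(T)\lesssim|\delta q(T)|+T^{-\lambda}|\delta p(T)|$. Gronwall's inequality gives $N(t)\le2N(T)$ and (6.2).

Now let $w_1=w_2$, so that $\delta q(\infty)=0$. Gronwall's inequality, applied backwards from infinity, gives
$$|\delta q(t)|\lesssim\int_t^\infty|W(s)|s^{-2}ds .$$
The number $W^*=\sup_{t\ge T}(T/t)^\lambda|W(t)|$ is finite because $N$ is bounded. Hence $|\dot W|\lesssim\kappa T^{-\lambda}t^{\lambda-1}W^*$. Since $\beta<1-\lambda$, integration gives $|W(t)-W(T)|\lesssim T^{\beta-1}W^*$. For large $T$ we conclude successively that
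$$|W(t)|\le(1+CT^{\beta-1})|W(T)|,\qquad|\delta q(t)|\lesssim\frac{|W(T)|}t,\qquad|W-\delta p|\lesssim\frac\kappa t|W(T)| .$$
At $t=T$, the last bound gives $|W(T)|\le(1+CT^{\beta-1})|\delta p(T)|$. Inserting these estimates into $\delta X(t)=-t\int_t^\infty\delta p(s)s^{-2}ds$ proves (6.3). ∎

Use $(q(T),p(T))$ as coordinates on $A_T$. At any fixed time,
$$dX\,dV=J(u)\,dq\,dp=J(u)\,du\,dp,\qquad J(u)=(1-|u|^2)^{-5/2}.\tag{6.5}$$
By (6.2), for $T\le t\le\infty$ the map
$$\Psi_t:(q(T),p(T))\mapsto(q(t),p(T)),\qquad q(\infty)=w,$$
differs from the identity by an $\epsilon_T$-Lipschitz map in the norm $|q|+T^{-\lambda}|p|$. For large $T$ it is therefore bi-Lipschitz, uniformly in $t$. Since $p(T)$ is bounded on $A_T$,
$$\text{the laws of }q(t)\text{ on }A_T,\ T\le t\le\infty,\text{ have uniformly bounded densities.}\tag{6.6}$$
In particular $A_T\subset\Omega_{\rm ac}$. This proves $\Omega_\theta\subset\Omega_{\rm ac}$.

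### 6.2. Asymptotics of trajectories

Now take $\theta=1/10$, $\beta=1/3$ and $\lambda=1/2$, and fix a large $T$. On $A_T$ we have $|q-w|+|u-w|\lesssim t^{-9/10}$. For $Y=G$ or $R$, (4.3) and (4.4) give
$$|Y(t,q,u)-Y(t,w,w)|\lesssim t^{-9/10}\big(k(t,q)+k(t,w)\big).$$
Also $|H\dot u|\lesssim k/t$. From (4.2), (4.5) and (6.6) we obtain
$$\|\dot{\tilde p}-\Gamma(w)\|_{L^1(A_T)}+\|G-G_\infty(w)\|_{L^1(A_T)}\lesssim t^{-1/10}.$$
Integrating, we find $x_+\in L^1(A_T)$ such that
$$p(t)=\Gamma(w)\log t-x_++\mathfrak r(t),\qquad\|\mathfrak r(t)\|_{L^1(A_T)}\lesssim t^{-1/10}.\tag{6.7}$$
In particular $\int_T^\infty|\mathfrak r|\,ds/s<\infty$ almost everywhere. Since $X(t)-tw=-t\int_t^\infty p(s)s^{-2}ds$, formula (1.3) follows. Thus $x_+$ is defined almost everywhere on $\Omega_{1/10}$, independently of $A$ and $T$.

We also need $(\Gamma(u)-\Gamma(w))\log t\to0$ in measure. By (6.7), the subset of $A_T$ where $|p(t)|>\log^2t$ has measure tending to zero. On the rest of $A_T$, (6.5) shows that the law of $u(t)$ has density $O(\log^6t)$. Moreover,
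$$\begin{aligned}|\Gamma(u)-\Gamma(w)|\lesssim{}&|\Gamma(u)-R(t,u,u)|+|\Gamma(w)-R(t,w,w)|\\&+t^{-9/10}\big(k(t,u)+k(t,w)\big).\end{aligned}$$
The integral of the right side over that set is $O(t^{-1/10}\log^6t)$, which proves the claim.

Consequently, in measure on $\Omega_{1/10}$,
$$\Phi_t:=\big(X-tu+\Gamma(u)\log t,\ V\big)\longrightarrow\Phi:=\Big(x_+,\ \frac w{\sqrt{1-|w|^2}}\Big).\tag{6.8}$$

### 6.3. Strong convergence

Here $|U|$ denotes the Lebesgue measure of a set. On $\Omega$ this measure is finite and equivalent to $\mu$. Each $\Phi_t$ is the flow followed by a shear, so it is injective and preserves Lebesgue measure. The function (1.4) is $(1_Uf_\alpha(t_0))\circ\Phi_t^{-1}$, extended by zero.

Let $U\subset\Omega_{1/10}$ be measurable and let $\epsilon>0$. We claim that there is a compact $U'\subset U$ with
$$|U'|\ge|U|-\epsilon,\qquad|\Phi(U')|\le|U|+\epsilon.\tag{6.9}$$
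Choose $A$, then $T$, and then a compact $U'\subset U\cap A_T$ of almost full measure on which $w$ and $x_+$ are continuous and (1.3) holds. On $U'$ consider the two maps
$$(q(T),p(T))\ \longmapsto\ (w,p(T))\ \longmapsto\ (w,x_+).$$
The first is $\Psi_\infty$. It is injective and increases volumes by a factor at most $(1+\epsilon_T)^6$.

If $w_1=w_2$, then $\delta X(t)\to\delta x_+$ by (1.3). So, by (6.3), the second map is $(1+\epsilon_T)$-Lipschitz on each fibre $\{w=\text{const}\}$. By Fubini's theorem it increases volumes by a factor at most $(1+\epsilon_T)^3$. Finally, for the weight in (6.5), $J(w)/J(u(T))\to1$ uniformly on $A$. This proves (6.9) for large $T$.

By (6.8), the measures $1_{\Phi_t(U)}\,dx\,dv$ converge weakly to the image under $\Phi$ of Lebesgue measure on $U$. Their densities are bounded by $1$, so the convergence holds against every $L^1$ function. Testing with the indicator of $\Phi(U')$ gives
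$$\lim_{t\to\infty}|\Phi_t(U)\cap\Phi(U')|\ge|U'| .$$
Since $|\Phi_t(U)|=|U|$, (6.9) implies
$$\limsup_{t\to\infty}|\Phi_t(U)\,\triangle\,\Phi(U')|\le3\epsilon .$$
So $1_{\Phi_t(U)}$ is Cauchy in $L^1$ for every such $U$.

Approximate $1_{\Omega_{1/10}}f_\alpha(t_0)$ by simple functions. Since transport by $\Phi_t$ is an $L^1$ isometry, (1.4) converges in $L^1$. The uniform $L^\infty$ bound gives convergence in $L^\gamma$ for all finite $\gamma$. This proves Proposition 6.1 and Theorem B. ∎

## 7. Absolute continuity implies slow growth

**Proposition 7.1.** *For every admissible solution and every $\theta>0$, $\Omega_{\rm ac}\subset\Omega_\theta$.*

*Proof.* By (2.4), $\Omega_{\rm ac}$ is covered by countably many sets $A$ with the following properties:

- the law of $w$ on $A$ has bounded density;
- $w(A)$ lies in a compact subset of $\operatorname{int}K$, for some compact $K\subset\mathcal O$;
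- $t^{1/2}|q-w|\to0$ uniformly on $A$.

By Lemma 4.3, it suffices to prove $\tilde p=O(t^\theta)$ almost everywhere on $A$ for each $0<\theta<1/2$.

Fix $0<\epsilon<1$, take $T=T_i$ large, and set
$$P(t)=T^{1/2}(t/T)^\theta,\qquad\sigma(t)=\epsilon t^{-1/2}.$$
For $t\ge T$ we have $q\in K$ and $|q-w|\le\sigma$ on $A$, and $P\le t^{1/2}\le c_0t$. The constants below are independent of $\epsilon$ and $T$. We show that few particles cross the barrier $|\tilde p|=P$.

First, $\mu\big(A\cap\{|\tilde p(T)|>P(T)/2\}\big)\to0$ as $i\to\infty$. Indeed, by (2.4) we may disregard the particles with $|p(T)|>T^{1/2}/4$. The remaining ones have density $O(T^{3/2})$ and lie in $\{g\gtrsim T^{1/2}\}$, which has volume $O(T^{-3})$.

Next let $A(t)=A\cap\{|\tilde p(t)|\le P(t)\}$. We claim that
$$\int_{A(t)}|\dot{\tilde p}|\,d\mu\lesssim P^{1/2}+\sigma P^2.\tag{7.1}$$
Split $n_{A(t)}=n_1+n_2$, where $n_1$ is the restriction to $\{g\le P\}$.

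On $\{g>P\}$, Lemmas 2.2 and 4.2 give $n_2\lesssim\min(t,g)^3$ and $|\dot{\tilde p}|\lesssim b(1+g/t)$. This region contributes at most $C\int_Kbg^3\lesssim1$.

On $\{g\le P\}$, we have $n_1\lesssim P^3$ and $|\dot{\tilde p}|\lesssim g+gb/t+In$. Since $n_1$ has bounded mass, the first two terms contribute at most
$$C\|n_1\|_{6/5}+Ct^{-1}\|n_1\|_3\lesssim P^{1/2}+P^2/t\lesssim P^{1/2}.$$
For the last term, $\int n_1\,In=\int n\,In_1\lesssim\|In_1\|_\infty$. The bound on the law of $w$ gives
$$\int_{|y'-y|<h}n_1\,dy'\lesssim\min\big(P^3h^3,\ (h+\sigma)^3,\ 1\big).$$
Splitting at $h=\sigma/P$ and $h=1$, we obtain
$$In_1(y)=2\int_0^\infty h^{-3}\int_{|y'-y|<h}n_1\,dy'\,dh\lesssim1+\sigma P^2 .$$
This proves (7.1).

A particle of $A$ that starts with $|\tilde p(T)|\le P(T)/2$ and later reaches $|\tilde p|=P$ satisfies
$$\int_T^\infty1_{A(t)}\frac{|\dot{\tilde p}|}P\,\frac{dt}t\ge\frac12,$$
because $P$ increases. By (7.1), the measure of these particles is at most
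$$C\int_T^\infty\big(P^{-1/2}+\sigma P\big)\frac{dt}t\lesssim T^{-1/4}+\epsilon .$$
Let $i\to\infty$ and then $\epsilon\to0$. ∎

*Proof of Theorem C.* Propositions 6.1 and 7.1 show that $\Omega_{\rm ac}=\Omega_\theta$ for $0<\theta<1/3$ and that this set scatters. Conversely, if $\Omega$ scatters, integrating (1.4) in $x$ shows that the density of the law of $V(t)$ converges in $L^1$. Hence the law of $w$ is absolutely continuous. ∎

## 8. Vlasov–Poisson and moving point charges

Consider finitely many species and finitely many point charges, with charges $Z_l$ and masses $M_l>0$:
$$\begin{gathered}\partial_tf_\alpha+v\cdot\nabla_xf_\alpha+\tfrac{e_\alpha}{m_\alpha}\Big(E+\sum_lZ_lE^0(x-\xi_l)\Big)\cdot\nabla_vf_\alpha=0,\qquad E=E^0*\rho,\\ M_l\,\xi_l''=Z_l\Big(E(t,\xi_l)+\sum_{l'\ne l}Z_{l'}E^0(\xi_l-\xi_{l'})\Big).\end{gathered}$$
Assume either that there are no point charges, in which case the $e_\alpha$ may have arbitrary signs, or that all charges have the same sign. See [26, 28] for global existence without point charges. The model with point charges was introduced in [8], and global existence in three dimensions is due to [17].

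**Theorem D.** *Consider a global $C^1$ solution with $f_\alpha\ge0$ whose supports over bounded time intervals are compact and avoid the point charges. Then $w=\lim X/t$ exists almost everywhere, and each $w_l=\lim\xi_l/t$ exists. Theorems B and C hold with $\hat v$ replaced by $v$ and*
$$\Gamma_\alpha(y)=\frac{e_\alpha}{m_\alpha}\Big(\int_\Omega e\,E^0(y-w)\,d\mu+\sum_lZ_lE^0(y-w_l)\Big).$$
*In the axisymmetric case, the point charges move on the axis.*

*Proof.* Put $u=V$ and $\mathfrak p=|p|$. Let $\mathcal U$ be the total Coulomb energy, without the self-energies of the point charges. The sign assumption gives $\mathcal U\ge\frac12\|E\|_2^2$. Let
$$\mathcal T=\tfrac12\int m|u-q|^2d\mu+\tfrac12\sum_lM_l|\xi_l'-\xi_l/t|^2 .$$
Along each trajectory,
$$\frac d{dt}\frac{|p|^2}{2t}=-\frac{|p|^2}{2t^2}+p\cdot\frac{dV}{dt}.$$
Since $\mathcal U$ is homogeneous of degree $-1$ in the positions, the mass-weighted sum of the last terms is $-t\mathcal U'-\mathcal U$. This gives the identity $(t\mathcal T+t\mathcal U)'=-\mathcal T$, as in [14, 25].

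Hence $t\mathcal T$, $t\|E\|_2^2$ and $\int\mathcal T\,dt$ are bounded. The consequences drawn from (2.1) in Section 2 hold with $\langle V\rangle=1$, $\psi=0$ and $\mathbb B$ replaced by $\mathbb R^3$. In addition, $\xi_l/t=w_l+O(t^{-1/2})$.

Let $\mathcal O$ be the complement of the points $w_l$. The rescaled total field is
$$\mathcal E=E^0*\varrho+\sum_lZ_lE^0(\cdot-\xi_l/t).$$
For large $t$, Proposition 4.1 holds on a ball containing $K'$, with
$$G=0,\qquad g=1,\qquad R=\tfrac em\,\eta(u)\eta(y)\,\mathcal E .$$
Indeed, near $K'$ the point charges and the part of $\varrho$ outside a neighbourhood of $K'$ generate uniformly smooth fields. Thus $|R|\lesssim1+In$. The bound on $t\|E\|_2^2$ controls $R$ in $L^2$. The Calderón–Zygmund inequality and (2.7) control $\nabla_yR$ as before. Splitting the kernel $E^0$ and using (2.3) gives (4.5).

Sections 5–7 use only Section 2, Proposition 4.1 and the characteristic equations. They apply with $J=1$, and with $K=\{|y|\le a,\ r(y)\ge1/a\}$, $a\to\infty$, in Section 5. ∎
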